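# Minkowski bounds for finite symmetries of rational conformal field theories via twisted partition functions modulo $p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V$ be a unitary strongly rational vertex operator algebra of central charge $c$. We show that every finite $p$-group of automorphisms of $V$ embeds in $\mathsf U(p^m)^r$, where $m=\lfloor c/(p-1)\rfloor$ and $r=\lfloor pc/(p-1)\rfloor$. The value of $m$ is optimal for every prime. For $p\ge n+1$, the $p$-groups occurring in central charge at most $n$ are exactly the finite $p$-subgroups of $\mathbb T^n\rtimes\mathsf{GL}_n(\mathbb Z)$. The bounds extend to full rational conformal field theories, and no anomaly is required. As a consequence, Monster symmetry forces $c_L+c_R\ge24$, the value attained by the moonshine module.

## 1. Introduction

The central charge bounds the continuous symmetry of a rational conformal field theory: the rank of its Lie algebra of currents is at most $c$, by a theorem of Dong and Mason [DM]. We consider the corresponding problem for finite groups. Every finite group occurs when $c$ is large [DRW], so the question is which ones occur for a given $c$. A lattice theory of rank $n$ has a torus $\mathbb T^n$ of symmetries, extended by a finite subgroup of $\mathsf{GL}_n(\mathbb Z)$, and Minkowski's theorem [Mi] bounds that subgroup prime by prime. A general theory has neither a torus nor a lattice.

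The closest earlier result is due to Kobayashi and Barkeshli [KB]. They prove $c\ge m(p-1)$ for rational theories whose *anomaly* forces $p^m$-fold degeneracy in a twisted sector. They obtain no bound for abelian groups without such an anomaly. Here we bound the group itself. Throughout, automorphisms are unitary.

**Theorem 1.1 (Minkowski bound).** *Let $V$ be a unitary strongly rational vertex operator algebra of central charge $c$, and let $P$ be a finite $p$-group of automorphisms of $V$. Then $P$ embeds in $\mathsf U(p^m)^r$, where*
$$m=\Big\lfloor\frac{c}{p-1}\Big\rfloor,\qquad r=\Big\lfloor\frac{pc}{p-1}\Big\rfloor. \tag{1}$$
*In particular, $P$ is abelian if $p>c+1$.*

The value of $m$ is attained whenever $p-1$ divides $c$. For integer $c$, the value of $r$ is attained if $p=2$ or $p>c+1$ (Proposition 5.2). For large primes the answer is complete.

**Theorem 1.2 (Classification at large primes).** *Let $n\ge1$ be an integer and $p\ge n+1$ a prime. A finite $p$-group acts faithfully on some unitary strongly rational vertex operator algebra of central charge at most $n$ if and only if it embeds in $\mathbb T^n\rtimes\mathsf{GL}_n(\mathbb Z)$. If the group does not embed in $\mathbb T^n$, then every such algebra is a lattice algebra of rank $n=p-1$.*

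For full theories, defined in Section 2.2, we obtain the following.

**Theorem 1.3 (Full theories).** *Let $P$ be a finite $p$-group of symmetries of a unitary rational conformal field theory with central charges $c_L,c_R$. The conclusion of Theorem 1.1 holds with $c=c_L+c_R$. If $P$ is anomaly-free, it holds with $c=(c_L+c_R)/2$. Consequently, a theory with Monster symmetry has $c_L+c_R\ge24$, whatever its anomaly.*

The argument falls into three parts.

**(i) Equivariant partition functions.** Pairing a theory with its mirror image cancels the anomaly. All cases then reduce to a modular covariant family of twisted partition functions, and such families pass to subgroups and quotients.

**(ii) Divisibility.** A modular function whose expansions at certain cusps are divisible by $p^w$ must have a pole of order proportional to $w$. This principle and its proof are due to [KB]. We apply it to two combinations of twisted partition functions. One is a product of sums over all twisted sectors and bounds $r$. The other gauges a central element and bounds $m$.

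**(iii) Equality.** When the inequality is an equality, we determine the chiral character modulo $p$. This produces currents, and then a lattice.

The passage to vertex operator algebras, the bound on $r$ and the equality case are the new ingredients. We do not bound coprime actions, so we obtain Jordan's theorem only for nilpotent groups (Corollary 6.1 and Remark 6.3).

### Organization

Section 2 collects the results we cite and constructs the equivariant partition functions. Section 3 proves the inequality and treats its equality case. Section 4 constructs the two functions to which it is applied. Section 5 proves the three theorems. Section 6 draws consequences for general finite groups.

## 2. Notation and preliminaries

Put $\Gamma=\mathsf{SL}_2(\mathbb Z)$ and $T=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. For $\gamma=(\gamma_{ij})\in\Gamma$ put $\gamma^*=J\gamma J$, where $J=\operatorname{diag}(-1,1)$. For $\tau,\sigma$ in the upper half plane $\mathbb H$, write $q=e^{2\pi i\tau}$ and $\tilde q=e^{2\pi i\sigma}$. The group $\Gamma$ acts on functions by
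$$(f|\gamma)(\tau)=f(\gamma\tau),\qquad(\Phi|\gamma)(\tau,\sigma)=\Phi(\gamma\tau,\gamma^*\sigma).$$
Let $\mathcal O$ be the ring of all algebraic integers. Fix a prime $p$ and a maximal ideal $\mathfrak p\subset\mathcal O$ containing $p$.

### 2.1. Vertex operator algebras

From now on, VOA means a unitary vertex operator algebra that is strongly rational: simple, self-dual, of CFT type, rational and $C_2$-cofinite. We use four known facts about a VOA $V$.

- **(V1)** The category $\operatorname{Rep}V$ is modular [Hu]. The central charge and the conformal weights are rational. The characters converge on $\mathbb H$ and transform under $\Gamma$ by the normalized $S$- and $T$-matrices of $\operatorname{Rep}V$. They are invariant under some principal congruence subgroup $\Gamma(M)$ [Zh, DLN].
- **(V2)** Every simple module is unitarizable [OA]. Hence every simple module other than $V$ has positive lowest weight. It follows that categorical dimensions equal Frobenius–Perron dimensions [DJX].
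- **(V3)** For a finite solvable group $G$ of automorphisms, $V^G$ is a VOA [CM]. One has $V=\bigoplus_\pi\pi\otimes X_\pi$, where all irreducible representations $\pi$ of $G$ occur. The assignment $\pi^*\mapsto X_\pi$ embeds $\operatorname{Rep}G$ as a full braided subcategory of $\operatorname{Rep}V^G$ [Mc].
- **(V4)** The Lie algebra $V_1$ is reductive. For a Cartan subalgebra $H$, the double commutant of $H$ in $V$ is a lattice algebra $V_L$, with $L\subset H$ even, positive definite and of full rank. Moreover $\dim H\le c$, and equality implies $V=V_L$ [DM, Ma].

The preprint [OA] enters only through the positivity of weights in (V2). That positivity may instead be imposed as a hypothesis on the algebras involved.

### 2.2. Full theories and their symmetries

We use the categorical description of rational theories; see [FRS, FFRS] for the case $V_L=V_R$.

**Definition 2.1 (Full theory).** A *unitary rational conformal field theory* consists of VOAs $V_L,V_R$, a fusion category $\mathcal F$, and a braided equivalence
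$$Z(\mathcal F)\simeq\operatorname{Rep}V_L\boxtimes(\operatorname{Rep}V_R)^{\mathrm{rev}}.$$
A *symmetry group* is a group $G$ of isomorphism classes of invertible objects of $\mathcal F$. These objects span a subcategory $\operatorname{Vec}_G^\omega$, and $\omega\in H^3(G,\mathbb C^\times)$ is the *anomaly*.

The objects of $\mathcal F$ are the topological defects commuting with $V_L\otimes V_R$. The algebras $V_L,V_R$ need not be the maximal chiral algebras. Symmetries that act on the maximal chiral algebras are therefore included, by passing to fixed points.

### 2.3. Equivariant partition functions

**Definition 2.2.** Let $G$ be a finite group and $c_L,c_R\in\mathbb Q$. A *$G$-partition function* with central charges $(c_L,c_R)$ is a $G$-module
$$\mathcal H=\bigoplus_{g\in G}\ \bigoplus_{s,t\in\frac1M\mathbb Z_{\ge0}}\mathcal H_g(s,t),\qquad x\,\mathcal H_g(s,t)=\mathcal H_{xgx^{-1}}(s,t),$$
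for some $M$, with finite-dimensional summands and the three properties below. For commuting $g,h$ put
$$Z(g,h)=\sum_{s,t}\operatorname{tr}\big(h\,|\,\mathcal H_g(s,t)\big)\,q^{s-c_L/24}\,\tilde q^{\,t-c_R/24}.$$

- **(Z1)** $\mathcal H_1(0,0)$ is the trivial one-dimensional module, and $\mathcal H_g(0,0)=0$ for $g\ne1$.
- **(Z2)** Each $Z(g,h)$ converges absolutely on $\mathbb H^2$ and is invariant under $\Gamma(M)\times\Gamma(M)$.
- **(Z3)** There are roots of unity $\kappa(\gamma)$, independent of $g,h$, such that
$$Z(g,h)|\gamma=\kappa(\gamma)\,Z(g^{\gamma_{11}}h^{\gamma_{21}},\,g^{\gamma_{12}}h^{\gamma_{22}}).$$

**Lemma 2.3 (Subgroups and quotients).** *If $G$ has a partition function, then every subgroup and every quotient of $G$ has one with the same central charges.*

*Proof.* For a subgroup, keep the sectors indexed by its elements. For a normal subgroup $K$, grade $\mathcal H^K$ by $G/K$. Its traces are
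$$\frac1{|K|}\sum_{g\in\bar g,\ h\in\bar h,\ gh=hg}Z(g,h).$$
Properties (Z1) and (Z2) are immediate. Property (Z3) holds because $\Gamma$ permutes the commuting pairs compatibly with $G\to G/K$. ∎

**Proposition 2.4 (Twisted sectors).** *Let $(V_L,V_R,\mathcal F)$ be a full theory. If $\mathcal F$ has a fusion subcategory $\mathcal S$ equivalent to $\operatorname{Vec}_G$ or to $\operatorname{Rep}G$, then $G$ has a partition function with central charges $(c_L,c_R)$.*

*Proof.* In both cases $Z(\mathcal S)$ is the category of $G$-graded $G$-modules $Y=\bigoplus_gY_g$ with $xY_g=Y_{xgx^{-1}}$. For $X\in Z(\mathcal F)$, let $R(X)\in Z(\mathcal S)$ be the largest subobject of $X$ lying in $\mathcal S$, with the restricted half-braiding.

By [DMNO, Theorem 4.10 and its proof], $Z(\mathcal S)$ is the category of local modules over a connected étale algebra in $Z(\mathcal F)$. The functor $R$ is induction followed by projection onto local modules. By [KO, Theorems 4.1 and 4.5], it intertwines the unitary $S$-matrices and the twists. The spherical structures agree because all dimensions are positive, by (V2).

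A simple object $X$ of $Z(\mathcal F)$ is a tensor product $|X|$ of a simple $V_L$-module and a simple $V_R$-module. Put
$$\mathcal H=\bigoplus_XR(X)\otimes|X|,$$
graded by the two conformal weights. Then (Z1) follows from (V2) and $R(\mathbf 1)=\mathbf 1$, and (Z2) follows from (V1).

By (V1), the characters of the $|X|$ transform under $\Gamma$ by the modular data of $Z(\mathcal F)$, up to common roots of unity. The modular data of $Z(\mathcal S)$ act on the functions $(g,h)\mapsto\operatorname{tr}(h|Y_g)$ by the substitution in (Z3) [BK, Section 3.2]. Since $R$ intertwines the two actions, (Z3) follows. The choice between $S$ and $S^{-1}$ is immaterial, because dual modules have equal characters. ∎

**Corollary 2.5 (Doubling).**

1. *A finite solvable group $G$ of automorphisms of a VOA $V$ has a partition function with central charges $(c,c)$. Its part with $t=0$ lies in the sector $g=1$ and is isomorphic to $V$ as a graded $G$-module.*
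2. *Every symmetry group of a full theory has a partition function with central charges $(c_L+c_R,\,c_L+c_R)$.*

*Proof.* (1) Take $V_L=V_R=V^G$, $\mathcal F=\operatorname{Rep}V^G$ and $\mathcal S=\operatorname{Rep}G$. This is a full theory because $\mathcal F$ is modular [Mü]. By (V2), the part with $t=0$ comes from the objects $X\boxtimes\mathbf 1$. The functor $R$ sends $X_\pi\boxtimes\mathbf 1$ to $\pi^*$ in degree $1$, and it kills the other simple objects of this form. So this part is $\bigoplus_\pi\pi^*\otimes X_\pi$. The invariant bilinear form identifies it with $V$.

(2) Use the theory $(V_L\otimes V_R,\ V_R\otimes V_L,\ \mathcal F\boxtimes\mathcal F^{\mathrm{op}})$. Its fusion category contains $\operatorname{Vec}_G^\omega\boxtimes\operatorname{Vec}_G^{\omega^{-1}}$, whose diagonal is $\operatorname{Vec}_G$. ∎

## 3. Pole orders from divisibility

Lemmas 3.1 and 3.2 and Proposition 3.3 recast the argument of [KB, Section 2.2 and Appendix A]. We include proofs because we need unequal central charges and functions that are not partition functions. The use of a trace to remove $p$ from the level goes back to Serre [Se].

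### 3.1. The trace to level one

Let $\Delta=q\prod_{k\ge1}(1-q^k)^{24}$ and
$$u(\tau)=\Delta(\tau)/\Delta(p\tau)=q^{1-p}(1+\cdots).$$
This function is $\Gamma_0(p)$-invariant and has no zeros on $\mathbb H$. For $\gamma\notin\Gamma_0(p)$ there is an integer $k$ with
$$u|\gamma=p^{12}\,\Delta(\tau)\big/\Delta\big(\tfrac{\tau+k}p\big). \tag{2}$$
This is $p^{12}$ times a unit of $\mathcal O((q^{1/p}))$.

**Lemma 3.1 (No zero at infinity).** *Let $F$ be holomorphic on $\mathbb H$ and $\Gamma_0(p)$-invariant. Suppose that every $F|\gamma$ is a Laurent series in a root of $q$ with coefficients in $\mathcal O$. Then the reduction of $F$ modulo $\mathfrak p$ is zero or has order at most $0$ in $q$.*

*Proof.* Suppose the reduction is nonzero, of order $\rho$. For $k\ge1$ consider
$$F_k=\sum_{\gamma\in\Gamma_0(p)\backslash\Gamma}(F^ku)|\gamma.$$
This function is $\Gamma$-invariant, holomorphic on $\mathbb H$ and meromorphic at infinity. It is therefore a polynomial in $j=q^{-1}+744+\cdots$. The polynomial has coefficients in $\mathcal O$, because the expansion of $F_k$ does.

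By (2), $F_k\equiv F^ku$ modulo $\mathfrak p$. A nonzero polynomial in $j$ over $\mathcal O/\mathfrak p$ has order at most $0$. Thus $k\rho+1-p\le0$ for every $k$, and so $\rho\le0$. ∎

### 3.2. Restriction to Hecke curves

Call a holomorphic function $\Psi$ on $\mathbb H^2$ *integral* if, for some multiple $M$ of $p$, it is invariant under $\Gamma(M)\times\Gamma(M)$ and every $\Psi|\gamma$ has its Fourier expansion in $\mathcal O[[q^{1/M},\tilde q^{1/M}]][(q\tilde q)^{-1}]$.

Choose a prime $\ell\equiv-1\pmod M$, and put
$$B_\infty\tau=\ell\tau,\qquad B_k\tau=\frac{\tau+Mk}\ell\quad(0\le k<\ell).$$
To $\Psi$ we attach the finite family
$$\psi_{\delta,k}(\tau)=(\Psi|\delta)(\tau,B_k\tau),\qquad\delta\in\Gamma(M)\backslash\Gamma_0(p),\quad k\in\{\infty,0,\dots,\ell-1\}. \tag{3}$$

**Lemma 3.2 (Symmetric functions).** *If $\Psi$ is integral, every elementary symmetric polynomial in the family (3) satisfies the hypotheses of Lemma 3.1.*

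*Proof.* Let $\mathcal B$ be the set of integer matrices of determinant $\ell$ that are congruent to $J$ modulo $M$. The matrices
$$B_\infty=\begin{pmatrix}\ell&0\\0&1\end{pmatrix},\qquad B_k=-\begin{pmatrix}1&Mk\\0&\ell\end{pmatrix}$$
lie in $\mathcal B$. They represent the $\ell+1$ left $\Gamma$-orbits of integer matrices of determinant $\ell$, so they also represent $\Gamma(M)\backslash\mathcal B$.

For $\gamma\in\Gamma$, the map $B\mapsto(\gamma^*)^{-1}B\gamma$ preserves $\mathcal B$ and permutes these orbits. Hence there is a permutation $k\mapsto k'$ such that
$$\psi_{\delta,k}(\gamma\tau)=(\Psi|\delta\gamma)(\tau,B_{k'}\tau).$$
The right side is a Laurent series in $q^{1/M\ell}$ with coefficients in $\mathcal O$. The same identity shows that $\Gamma_0(p)$ permutes the family. ∎

### 3.3. The inequality and its equality case

An integral function $\Phi$ has *type* $(c_L,c_R)$ if, for every $\gamma$,
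$$\Phi|\gamma=q^{-c_L/24}\,\tilde q^{\,-c_R/24}\sum_{s,t\ge0}a_\gamma(s,t)\,q^s\tilde q^{\,t}.$$
It has *depth* $w\in\mathbb Z_{\ge0}$ if all $a_\gamma(s,t)$ lie in $p^w\mathcal O$ whenever $\gamma\notin\Gamma_0(p)$. It is *unital* if $a_\gamma(0,0)$ is a root of unity whenever $\gamma\in\Gamma_0(p)$.

**Proposition 3.3 (Depth inequality).** *If $\Phi$ is unital of type $(c_L,c_R)$ and depth $w$, then $c_L+c_R\ge2(p-1)w$.*

*Proof.* By (2), $\Psi=\Phi^{12}u(\tau)^{-w}$ is integral. For $\delta\in\Gamma_0(p)$, the lowest term of $\Psi|\delta$ is a root of unity times $q^{(p-1)w-c_L/2}\,\tilde q^{\,-c_R/2}$.

The substitution $\sigma=B_k\tau$ gives $\tilde q$ order $\ell$ for one value of $k$, and order $1/\ell$ for the other $\ell$ values. Thus $\prod_k\psi_{\delta,k}$ has a root of unity as leading coefficient, and its order is
$$(\ell+1)\Big((p-1)w-\frac{c_L+c_R}2\Big).$$
Lemmas 3.1 and 3.2, applied to $\prod_{\delta,k}\psi_{\delta,k}$, show that this number is at most $0$. ∎

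**Proposition 3.4 (Equality).** *Let $\Phi$ have type $(c,c)$ and depth $w$, where $c=(p-1)w$, and suppose $a_1(0,0)=1$. Then*
$$\sum_sa_1(s,0)\,q^s\equiv\prod_{k\ge1}(1-q^k)^{-c}\pmod{\mathfrak p}.$$

Here $\Phi$ need not be unital.

*Proof.* By (2), $\Psi=\Phi^{24}\big(u(\tau)u(\sigma)\big)^{-w}$ is integral. For $\delta\in\Gamma_0(p)$, the expansion of $\Psi|\delta$ has only nonnegative exponents.

Let $F$ be an elementary symmetric polynomial in the family (3). Lemma 3.1, applied to $F$ minus its constant term, shows that $F$ is constant modulo $\mathfrak p$. So the reduction of each $\psi_{\delta,k}$ is a root of a monic polynomial over the algebraically closed field $\mathcal O/\mathfrak p$. It is therefore constant. In particular, $\Psi(\tau,\ell\tau)\equiv1$.

This holds for arbitrarily large $\ell$. Terms with a positive power of $\tilde q$ contribute only in orders at least $\ell/M$. Hence the coefficient of $\tilde q^{\,0}$ in $\Psi$ is congruent to $1$, that is,
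$$\Big(\sum_sa_1(s,0)q^s\Big)^{24}\equiv(q^{p-1}u)^w\equiv\prod_k(1-q^k)^{-24c}.$$
In a power series ring over $\mathcal O/\mathfrak p$, a root of unity with constant term $1$ equals $1$. So we may take $24$th roots. ∎

## 4. The abelian and central reductions

Let $P$ be a finite $p$-group and $\langle e\rangle$ a cyclic group of order prime to $p$. Fix a partition function for $P\times\langle e\rangle$, and put $c=(c_L+c_R)/2$. The element $e$ is needed only in Section 5.3.

### 4.1. Summing over twisted sectors

Suppose that $P=\prod_i\mathbb Z/n_i$ is abelian, of exponent $N$. Define
$$\Sigma=\sum_{g\in P}Z(g,e),\qquad\Phi^{\mathrm{ab}}=\prod_{k=0}^{N-1}\Sigma|T^k.$$

**Proposition 4.1 (Abelian groups).** *The function $\Phi^{\mathrm{ab}}$ has type $(Nc_L,Nc_R)$ and depth*
$$w=\frac N{p-1}\sum_i\Big(1-\frac1{n_i}\Big).$$
*It is unital if $e=1$. Consequently*
$$\sum_i\Big(1-\frac1{n_i}\Big)\le c. \tag{4}$$

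*Proof.* Let $(x,y)$ be the top row of $\gamma$. By (Z3),
$$\Sigma|\gamma=\kappa(\gamma)\sum_{g\in P}Z(g^xe^{\gamma_{21}},\,g^ye^{\gamma_{22}}).$$
This gives the type.

Put $P[x]=\{h\in P:h^x=1\}$. Since $\gcd(x,y)=1$, the map $h\mapsto h^y$ permutes $P[x]$. The sum over one coset $gP[x]$ is therefore $|P[x]|$ times the graded trace of $g^ye^{\gamma_{22}}$ on the $P[x]$-invariants of a single sector. So every coefficient of $\Sigma|\gamma$ is divisible by $|P[x]|$. If $e=1$, the vacuum coefficient is exactly $\kappa(\gamma)|P[x]|$, by (Z1).

The top left entry of $T^k\gamma$ is $\gamma_{11}+k\gamma_{21}$. For $\gamma\in\Gamma_0(p)$ it is prime to $p$ for every $k$, which proves unitality. For $\gamma\notin\Gamma_0(p)$ it runs through all residues modulo $N$. In that case $\Phi^{\mathrm{ab}}|\gamma$ is divisible by
$$\prod_{x\bmod N}|P[x]|=\prod_i\prod_{x\bmod N}\gcd(x,n_i).$$
The exponent of $p$ in the $i$th factor is
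$$\frac Np+\frac N{p^2}+\dots+\frac N{n_i}=\frac N{p-1}\Big(1-\frac1{n_i}\Big).$$
This gives the depth. Proposition 3.3 with $e=1$ now gives (4). ∎

### 4.2. Gauging a central element

Now let $P$ be arbitrary, and let $z\in P$ be central of order $p$. With $\zeta=e^{2\pi i/p}$, define
$$\Phi^z=\frac1p\sum_{j,k\bmod p}\zeta^j\,Z(z^j,z^ke).$$

**Proposition 4.2 (Central elements).** *Let $p^w$ be the least degree of an irreducible representation of $P$ in which $z$ acts nontrivially. Then $\Phi^z$ has type $(c_L,c_R)$ and depth $w$. It is unital if $e=1$. Consequently $w(p-1)\le c$.*

*Proof.* Apply (Z3) and substitute $(j',k')=(j,k)\gamma$, so that $j=j'\gamma_{22}-k'\gamma_{21}$. The normalized sum over $k'$ is then the projection $\Pi$ onto the eigenspace $z=\zeta^{\gamma_{21}}$. Hence
$$a_\gamma(s,t)=\kappa(\gamma)\sum_{j\bmod p}\zeta^{j\gamma_{22}}\operatorname{tr}\big(e^{\gamma_{22}}\,\big|\,\Pi\,\mathcal H_{z^je^{\gamma_{21}}}(s,t)\big).$$
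These numbers lie in $\mathcal O$. If $e=1$ and $p\mid\gamma_{21}$, then $a_\gamma(0,0)=\kappa(\gamma)$ by (Z1).

The sectors that appear are indexed by central elements, so each eigenspace of $e$ in the formula is a $P$-module. If $p\nmid\gamma_{21}$, then $z$ acts nontrivially on all its constituents. Their degrees are powers of $p$ and are at least $p^w$. This gives the depth, and Proposition 3.3 gives the inequality. ∎

**Remark 4.3 (Relation to anomalies).** Gauging a central subgroup turns the extension class into a mixed anomaly [Ta], and $\Phi^z$ is a trace of the dual symmetry. For $c_L=c_R$, the inequality in Proposition 4.2 is thus [KB, Theorem 2.4] applied to the gauged theory. Proposition 4.1 involves no degeneracy of energy levels. Its divisibility comes from the orthogonality of characters.

## 5. General finite $p$-groups

### 5.1. The embedding

**Theorem 5.1.** *If a finite $p$-group $P$ has a partition function with $c_L+c_R=2c$, then $P$ embeds in $\mathsf U(p^m)^r$, with $m,r$ as in (1).*

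*Proof.* Let $\Omega\cong(\mathbb Z/p)^k$ be the group of central elements of order dividing $p$. Lemma 2.3 and (4) give $k(1-1/p)\le c$, so $k\le r$.

Choose a basis $\lambda_1,\dots,\lambda_k$ of the dual of $\Omega$. Choose irreducible representations $\pi_i$ of $P$ in which $\Omega$ acts by $\lambda_i$. The intersection of their kernels is normal and meets $\Omega$ trivially, so it is trivial. Thus $P$ embeds in $\prod_iQ_i$, where $Q_i=P/\ker\pi_i$.

Each $Q_i$ has cyclic centre, by Schur's lemma. Its central subgroup $\langle z\rangle$ of order $p$ therefore lies in every nontrivial normal subgroup. By Lemma 2.3 and Proposition 4.2, $Q_i$ has an irreducible representation of degree at most $p^m$ that is nontrivial on $z$. This representation is faithful. ∎

*Proof of Theorem 1.1.* Combine Corollary 2.5(1) with Theorem 5.1. ∎

*Proof of Theorem 1.3.* The first two assertions follow from Theorem 5.1, using Corollary 2.5(2) and Proposition 2.4 respectively.

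The Monster $\mathbb M$ has a nonabelian Sylow $13$-subgroup $13^{1+2}$ [At], and $H^3(\mathbb M,\mathbb C^\times)$ has no $13$-torsion [JT]. So this subgroup is anomaly-free in every theory with Monster symmetry. Since it is nonabelian, $m\ge1$, which gives $(c_L+c_R)/2\ge12$. ∎

The moonshine module has $(c_L,c_R)=(24,0)$, so the last bound is attained.

### 5.2. Extremal examples

**Proposition 5.2 (Sharpness).** *Let $m,n\ge1$.*

1. *An extraspecial group of order $p^{1+2m}$ acts faithfully on a VOA of central charge $m(p-1)$. It embeds in no power of $\mathsf U(d)$ with $d<p^m$.*
2. *The groups $(\mathbb Z/p)^n$ and $(\mathbb Z/2)^{2n}$ act faithfully on a VOA of central charge $n$.*

*Proof.* (1) The group $\mathsf{PU}(p)$ acts faithfully on $V_{A_{p-1}}$, which has central charge $p-1$. Let $P_0\subset\mathsf{PU}(p)$ be generated by the cyclic shift and by $\operatorname{diag}(e^{\pi ij(j+p)/p})_{j\bmod p}$. It is nonabelian of order $p^3$, with centre generated by $\operatorname{diag}(\zeta^j)$.

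Let $K$ be the kernel of the multiplication map $Z(P_0)^m\to Z(P_0)$. By (V3), the extraspecial group $P_0^m/K$ acts faithfully on $(V_{A_{p-1}}^{\otimes m})^K$. Its irreducible representations of degree greater than one all have degree $p^m$.

(2) Both groups lie in $\mathsf{SO}(3)^n$, which acts faithfully on $V_{A_1}^{\otimes n}$. ∎

### 5.3. The prime $p=c+1$

**Theorem 5.3 (Rigidity).** *Let $V$ be a VOA of central charge $p-1$. Let $P$ be a finite $p$-group of automorphisms that does not embed in $\mathbb T^{p-1}$. Then $V=V_L$ for a lattice $L$ that is preserved by $P$, and $P$ acts nontrivially on $L$.*

*Proof.* We first prove a congruence. We then use it to show that $V$ has currents, none of which is fixed by $P$.

If $P$ is nonabelian, choose $z\in Z(P)\cap[P,P]$ of order $p$, and put $U=V^{\langle z\rangle}$. If $P$ is abelian, it has at least $p$ cyclic factors, and (4) forces $P=(\mathbb Z/p)^p$. In this case put $U=V$. We claim that
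$$\sum_k\operatorname{tr}(e|U_k)\,q^k\equiv\prod_k(1-q^k)^{1-p}\pmod{\mathfrak p} \tag{5}$$
for every automorphism $e$ that has finite order prime to $p$ and commutes with $P$.

Use the partition function of Corollary 2.5(1) for $P\times\langle e\rangle$.

- If $P$ is nonabelian, then $\Phi^z$ has type $(p-1,p-1)$. It has depth $1$, because linear characters are trivial on $z$. Its part with $t=0$ is the left side of (5), so Proposition 3.4 gives the claim.
- If $P$ is abelian, then $\Phi^{\mathrm{ab}}$ has type $(p(p-1),p(p-1))$ and depth $p$. Its part with $t=0$ is the $p$th power of the left side of (5). Proposition 3.4 gives the claim, since taking $p$th powers is injective modulo $\mathfrak p$.

With $e=1$, (5) gives $\dim U_1\equiv-1\pmod p$. Hence $V_1\ne0$.

Suppose that $V_1^P\ne0$. Apply (V4) to $V^P$, with a Cartan subalgebra stable under adjoints. We obtain a lattice subalgebra $V_{\mathbb Z\alpha}\subset V^P$, with $\langle\alpha,\alpha\rangle=2k>0$, whose zero mode $\alpha_0$ is self-adjoint and has integer eigenvalues on $V$.

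The eigenspace $\alpha_0=2k$ in $U$ is the tensor product of the Fock module generated by $e^\alpha$ with the commutant of $\alpha$ in $U$. Its part of weight $k$ is spanned by $e^\alpha$. So the Laurent polynomial
$$f(x)=\operatorname{tr}(x^{\alpha_0}|U_k)$$
has coefficient $1$ at $x^{2k}$.

Now apply (5) with $e=x^{\alpha_0}$, where $x$ is a root of unity of order prime to $p$. It shows that $f$ takes the same value modulo $\mathfrak p$ at all such $x$. These roots of unity remain distinct modulo $\mathfrak p$, so $f$ is constant modulo $p$. This is a contradiction, and hence $V_1^P=0$.

A finite supersolvable group of automorphisms of a complex reductive Lie algebra preserves a Cartan subalgebra [BM]. Let $H\subset V_1$ be one preserved by $P$. Then $P$ preserves the lattice $L\subset H$ of (V4). It acts nontrivially on $L$, since $H\ne0$ and $H^P=0$. Thus $L$ has an automorphism of order $p$, and so $\operatorname{rank}L\ge p-1$. By (V4), $V=V_L$. ∎

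*Proof of Theorem 1.2.* We use two standard facts about lattice algebras [DN]. The automorphisms of $V_L$ that fix $\mathbb C\otimes L$ pointwise form $\operatorname{Hom}(L,\mathbb T)$. A fixed-point-free isometry of order $p$ lifts to an automorphism of order $p$.

By Minkowski's theorem, a nontrivial finite $p$-subgroup of $\mathsf{GL}_n(\mathbb Z)$ with $p\ge n+1$ exists only for $n=p-1$. It is then generated by an element $\nu$ of order $p$, which is fixed-point-free.

Let $P$ act faithfully on $V$, with $c\le n$. Unless $c=n=p-1$, formula (1) gives $m=0$ and $r\le n$, so $P$ embeds in $\mathbb T^n$. Thus, if $P$ does not embed in $\mathbb T^n$, Theorem 5.3 applies. It gives $V=V_L$ and
$$P\subset\operatorname{Hom}(L,\mathbb T)\rtimes\langle\nu\rangle\subset\mathbb T^n\rtimes\mathsf{GL}_n(\mathbb Z).$$

Conversely, a finite $p$-subgroup of $\mathbb T^n\rtimes\mathsf{GL}_n(\mathbb Z)$ lies in $\mathbb T^n$ or in some $\mathbb T^n\rtimes\langle\nu\rangle$. Give the character lattice $L$ of $\mathbb T^n$ an invariant even positive definite form. The group then acts faithfully on $V_L$. ∎

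## 6. Central charge bounds the rank

Letting the $n_i$ tend to infinity in (4) recovers the bound $c$ on the rank of a torus acting on a VOA. Inequality (4) says that finite $p$-groups obey almost the same bound, even when the theory has no currents. We record two consequences for other finite groups. By Corollary 2.5(2), both hold for full theories with $c$ replaced by $c_L+c_R$.

**Corollary 6.1 (Jordan's theorem for nilpotent groups).** *Every finite nilpotent group of automorphisms of a VOA has an abelian normal subgroup that is generated by at most $2c$ elements and whose index is bounded in terms of $c$ alone.*

*Proof.* Representations of $p$-groups are monomial. By Theorem 1.1, the Sylow $p$-subgroup therefore has an abelian normal subgroup of index at most $((p^m)!)^r$. This bound equals $1$ for $p>c+1$. Take the product of these subgroups over all $p$, and use (4) to bound the number of generators. ∎

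**Corollary 6.2 (Simple groups).** *Apart from the groups $\mathsf{PSL}_2$ over finite fields, only finitely many nonabelian finite simple groups act faithfully on VOAs of central charge at most $c$.*

*Proof.* We use the classification of finite simple groups. By Lemma 2.3 and (4), every elementary abelian section has rank at most $2c$. This bounds the degree of an alternating group. For a group of Lie type it bounds the rank, through the Weyl group, and the degree of the field, through a root subgroup. Outside type $A_1$, the Sylow subgroup in the defining characteristic is nonabelian. So that characteristic is at most $c+1$. ∎

**Remark 6.3 (Remaining problems).** Torus partition functions involve only commuting pairs. Our argument gives no bound on the order of a coprime action, as in $\mathbb Z/p\rtimes\mathbb Z/(p-1)$. We therefore do not prove Jordan's theorem for arbitrary finite groups, and we do not exclude $\mathsf{PSL}_2(p)$ for large $p$. We also do not know whether $r$ is optimal for odd $p<c+1$. Finally, rationality is used essentially in (Z2), and nothing is claimed for irrational theories.

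## References

[At] J. H. Conway, R. T. Curtis, S. P. Norton, R. A. Parker, R. A. Wilson, *Atlas of finite groups*, Oxford University Press, 1985.

[BK] B. Bakalov, A. Kirillov Jr., *Lectures on tensor categories and modular functors*, Amer. Math. Soc., 2001.

[BM] A. Borel, G. D. Mostow, *On semi-simple automorphisms of Lie algebras*, Ann. of Math. 61 (1955).

[CM] S. Carnahan, M. Miyamoto, *Regularity of fixed-point vertex operator subalgebras*, arXiv:1603.05645.

[DJX] C. Dong, X. Jiao, F. Xu, *Quantum dimensions and quantum Galois theory*, Trans. Amer. Math. Soc. 365 (2013).

[DLN] C. Dong, X. Lin, S.-H. Ng, *Congruence property in conformal field theory*, Algebra Number Theory 9 (2015).

[DM] C. Dong, G. Mason, *Rational vertex operator algebras and the effective central charge*, Int. Math. Res. Not. (2004).

[DMNO] A. Davydov, M. Müger, D. Nikshych, V. Ostrik, *The Witt group of non-degenerate braided fusion categories*, J. Reine Angew. Math. 677 (2013).

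[DN] C. Dong, K. Nagatomo, *Automorphism groups and twisted modules for lattice vertex operator algebras*, Contemp. Math. 248 (1999).

[DRW] C. Dong, L. Ren, H. Wang, *Finite groups as full automorphism groups of holomorphic vertex operator algebras*, arXiv:2612.41424.

[FFRS] J. Fröhlich, J. Fuchs, I. Runkel, C. Schweigert, *Duality and defects in rational conformal field theory*, Nuclear Phys. B 763 (2007).

[FRS] J. Fuchs, I. Runkel, C. Schweigert, *TFT construction of RCFT correlators I: Partition functions*, Nuclear Phys. B 646 (2002).

[Hu] Y.-Z. Huang, *Rigidity and modularity of vertex tensor categories*, Commun. Contemp. Math. 10 (2008).

[JT] T. Johnson-Freyd, D. Treumann, *Third homology of some sporadic finite groups*, SIGMA 15 (2019).

[KB] R. Kobayashi, M. Barkeshli, *Anomaly bounds on central charge in quantum spin chains*, arXiv:2612.49180.

[KO] A. Kirillov Jr., V. Ostrik, *On a $q$-analogue of the McKay correspondence and the ADE classification of $\widehat{\mathfrak{sl}}_2$ conformal field theories*, Adv. Math. 171 (2002).

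[Ma] G. Mason, *Lattice subalgebras of strongly regular vertex operator algebras*, in: Conformal field theory, automorphic forms and related topics, Springer, 2014.

[Mc] R. McRae, *On the tensor structure of modules for compact orbifold vertex operator algebras*, Math. Z. 296 (2020).

[Mi] H. Minkowski, *Zur Theorie der positiven quadratischen Formen*, J. Reine Angew. Math. 101 (1887).

[Mü] M. Müger, *From subfactors to categories and topology II*, J. Pure Appl. Algebra 180 (2003).

[OA] OpenAI, *Strongly rational unitary vertex operator algebras and conformal nets*, preprint, September 2026, github.com/openai/math.

[Se] J.-P. Serre, *Formes modulaires et fonctions zêta $p$-adiques*, Lecture Notes in Math. 350, Springer, 1973.

[Ta] Y. Tachikawa, *On gauging finite subgroups*, SciPost Phys. 8 (2020).

[Zh] Y. Zhu, *Modular invariance of characters of vertex operator algebras*, J. Amer. Math. Soc. 9 (1996).
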